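\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\F}{\mathbb F}
\newcommand*{\Ex}{\mathbb E}
\newcommand*{\Prob}{\mathbb P}
\newcommand*{\Ideals}{\mathbb I}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Calk}{\mathcal Q}
\newcommand*{\Hils}{\mathcal H}
\newcommand*{\Loc}{\mathcal C}
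\newcommand*{\U}{\mathcal U}
\newcommand*{\cont}{\mathfrak c}
\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Star}{\(^*\)\nobreakdash-}
\newcommand*{\HS}{\mathrm{HS}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}
\title{The ideal structure of
  \(\Bound(\Hils)\otimes\Bound(\Hils)\) is universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let~\(\Bound\) be the \(\Cst\)-algebra of bounded operators on a
  separable, infinite-dimensional Hilbert space.  We prove that a
  \(\Cst\)-algebra is a hereditary subalgebra in a quotient of the
  minimal tensor product \(\Bound\otimes\Bound\) if and only if its
  cardinality is at most the continuum~\(\cont\).  So the intervals in
  the ideal lattice of \(\Bound\otimes\Bound\) are exactly the ideal
  lattices of these \(\Cst\)-algebras, and the locally closed
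  subspaces of its primitive ideal space are exactly their primitive
  ideal spaces.  All of them occur in one fibre of the quasi-orbit
  map.  In particular, \(\Bound\otimes\Bound\) has \(2^\cont\)~ideals,
  and it has a prime ideal that is not primitive.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

When a \(\Cst\)-algebra~\(B\) is built from a
\(\Cst\)-algebra~\(A\), one hopes that~\(A\) controls the ideal
lattice~\(\Ideals(B)\) and the primitive ideal space~\(\check B\).
Kwa\'sniewski and Meyer~\cite{KM} express this control through a
quasi-orbit map \(\varrho\colon\check B\to\check A/{\sim}\).  It
accounts for the ideals induced from~\(A\).  To find the other ideals,
one must understand the fibres of~\(\varrho\).  For separable crossed
products by amenable groups, the solution of the Effros--Hahn
Conjecture~\cite{GR} relates them to the stabiliser groups.  For a
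minimal tensor product with an exact factor, the prime ideal space is
the product of the prime ideal spaces of the factors (see
\cite[Section~2]{BK}).  Without exactness there may be more prime
ideals (see \cite{Tomiyama, Lazar}), and little is known about them.

The basic test case is \(\Bound\otimes\Bound\), where
\(\Bound\defeq\Bound(\ell^2\N)\).  The compact operators~\(\Comp\)
form the only non-trivial ideal in~\(\Bound\).  Let
\(\Calk\defeq\Bound/\Comp\) and
\[
  J_-\defeq\Comp\otimes\Bound+\Bound\otimes\Comp,\qquad
  J_+\defeq\ker(\Bound\otimes\Bound\to\Calk\otimes\Calk).
\]
There are six sums of product ideals in \(\Bound\otimes\Bound\).
Wassermann~\cite{Wassermann:pathology} discovered in 1978 that there
are further ideals.  Ozawa~\cite{Ozawa} used expanders to prove
\(J_-\neq J_+\), answering a question of Kirchberg.  Ozawa and
Pisier~\cite{OP} found a continuum of \(\Cst\)-norms on the algebraic
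tensor product \(\Bound\odot\Bound\); these give ideals in the maximal
tensor product, but not in the minimal one.  We know of no earlier
result that decides whether \(\Ideals(\Bound\otimes\Bound)\) is
finite.

Our main result, Theorem~\ref{the:main}, determines which
\(\Cst\)-algebras are hereditary subalgebras in quotients of
\(\Bound\otimes\Bound\).  Cardinality is the only restriction:
\emph{every \(\Cst\)-algebra with at most \(\cont=2^{\aleph_0}\)
  elements is a full hereditary subalgebra of~\(J'/J\) for some ideals
  \(J_-\subseteq J\subseteq J'\subseteq J_+\).}  Thus the tensor
square of an algebra with three ideals contains the ideal structure of
every separable \(\Cst\)-algebra, and of every \(\Cst\)-algebra of
operators on a separable Hilbert space.

It is enough to realise the full \(\Cst\)-algebra of a free group
on~\(\cont\) generators as a corner in a quotient of
\(\Bound\otimes\Bound\).  The difficulty is to keep this corner small.
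It contains the compression of \(a\otimes b\) for all bounded
operators \(a,b\), and these may be tailored to whatever construction
we make.  So we need estimates that hold for all \(a\) and~\(b\).

We pass to a corner and a quotient three times.  In
Section~\ref{sec:Kazhdan}, a Kazhdan projection reduces the problem to
tensor products of matrices.  Such projections have been used for
non-exactness phenomena since~\cite{Wassermann:T}; compare
also~\cite{Ozawa}.  Sections \ref{sec:rigid} and~\ref{sec:signs}
contain the main new construction.  It attaches random signs to the
vertices of a graph, and neither tensor factor has access to them.  An
operator \(a\otimes b\) can compensate for these signs along an edge,
but not between distant vertices.  Two ingredients here are borrowed
from theoretical computer science, namely, graphs of rank-one
differences, as in the short code~\cite{short}, and noisy parity
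tests~\cite{Hastad}.  In Section~\ref{sec:symmetric}, we apply this to
graphs built from symmetric groups.  Compressing to matrix
coefficients of the standard representation leaves only a group
algebra.

The main theorem is stated in Section~\ref{sec:main}.
Section~\ref{sec:applications} contains applications to the number of
ideals, to Dixmier's problem on prime ideals, and to quasi-orbit maps.

\section{Corners in quotients}
\label{sec:main}

Ideals are closed and two-sided unless stated otherwise,
and~\(\otimes\) is the minimal tensor product.  Inner products are
linear in the first variable, and \(\norm{\cdot}_\HS\) is the
unnormalised Hilbert--Schmidt norm.  We write~\(\Ex\) for expectations
and for averages over finite sets.  Let \(F(Y)\) be the free group on
a set~\(Y\), and let \(F(n)\defeq F(\{1,\dotsc,n\})\).

\begin{definition}
  A \(\Cst\)-algebra is a \emph{quotient corner} of~\(B\) if it is
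  isomorphic to \(p(B/J)p\) for some \(J\in\Ideals(B)\) and some
  projection \(p\in B/J\).
\end{definition}

Let \(J'/J\) be the ideal generated by~\(p\).  By the Rieffel
correspondence, \(I\mapsto p(I/J)p\) is an isomorphism from the
interval \([J,J']\subseteq\Ideals(B)\) onto \(\Ideals(p(B/J)p)\).  In
particular, a quotient of a corner is a corner in a quotient.  So
being a quotient corner is a transitive relation.

\begin{theorem}
  \label{the:main}
  For a \(\Cst\)-algebra~\(D\), the following are equivalent:
  \begin{enumerate}
  \item \label{the:main1}%
    \(D\) has cardinality at most~\(\cont\);
  \item \label{the:main2}%
    \(D\) is isomorphic to a hereditary subalgebra in a quotient of
    \(\Bound\otimes\Bound\);
  \item \label{the:main3}%
    \(D\) is isomorphic to a full hereditary subalgebra of~\(J'/J\)
    for some ideals \(J_-\subseteq J\subseteq J'\subseteq J_+\) in
    \(\Bound\otimes\Bound\).
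  \end{enumerate}
\end{theorem}

\begin{corollary}
  \label{cor:spaces}
  Up to isomorphism, the intervals \([J,J']\) in
  \(\Ideals(\Bound\otimes\Bound)\) are the lattices \(\Ideals(D)\) for
  \(\Cst\)-algebras~\(D\) of cardinality at most~\(\cont\).  Up to
  homeomorphism, the locally closed subspaces of the primitive ideal
  space of \(\Bound\otimes\Bound\) are the spaces~\(\check D\) for
  these~\(D\).
\end{corollary}

\begin{proof}
  These intervals and subspaces are the ideal lattices and primitive
  ideal spaces of the subquotients~\(J'/J\).  Both are unchanged when
  we pass to a full hereditary subalgebra.
\end{proof}

We reduce Theorem~\ref{the:main} to one special case.

\begin{proposition}
  \label{pro:free}
  The full group \(\Cst\)-algebra of a free group on~\(\cont\)
  generators is a quotient corner of \((\Bound\otimes\Bound)/J_-\).
\end{proposition}

\begin{lemma}
  \label{lem:maximal}
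  Any proper ideal \(J\supseteq J_-\) in \(\Bound\otimes\Bound\) is
  contained in~\(J_+\).
\end{lemma}

\begin{proof}
  The quotient by~\(J\) is the completion of \(\Calk\odot\Calk\) in a
  non-zero \(\Cst\)-seminorm.  This is a norm because a tensor product
  of central simple algebras is simple.  So it dominates the minimal
  norm by Takesaki's Theorem~\cite{Takesaki}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:main}}, assuming
  Proposition~\textup{\ref{pro:free}}]
  Clearly, \ref{the:main3} implies~\ref{the:main2}.  This
  implies~\ref{the:main1} because \(\Bound\otimes\Bound\) has
  cardinality~\(\cont\).

  Write the group \(\Cst\)-algebra in Proposition~\ref{pro:free} as
  \(C=p((\Bound\otimes\Bound)/J_0)p\) with \(J_0\supseteq J_-\).  Let
  \(J_0'/J_0\) be the ideal generated by~\(p\).  If
  \(J_0'=\Bound\otimes\Bound\), then~\(C\) has only one maximal ideal
  by Lemma~\ref{lem:maximal}.  This is false because~\(C\) has many
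  characters.  So \(J_0'\subseteq J_+\), again by
  Lemma~\ref{lem:maximal}.  Now assume~\ref{the:main1}.  The
  unitalisation of~\(D\) is generated by at most~\(\cont\) unitaries,
  so it is a quotient of~\(C\).  Thus \(D\cong I'/I\) for ideals
  \(I\subseteq I'\) in~\(C\).  The corresponding ideals
  \(J\subseteq J'\) in \([J_0,J_0']\) satisfy~\ref{the:main3}.
\end{proof}

Sections \ref{sec:Kazhdan}--\ref{sec:symmetric} prove
Proposition~\ref{pro:free}.

\section{Reduction to matrices}
\label{sec:Kazhdan}

Let \(\Gamma\defeq\mathrm{SL}_3(\Z)\) and fix a finite symmetric
generating set~\(S_0\).  The group~\(\Gamma\) has property~(T)
(see~\cite{BHV}).  So there is \(\vartheta<1\) such that, for any
unitary representation~\(\pi\), the spectrum of
\(\Ex_{s\in S_0}\pi(s)\) lies in \([-1,\vartheta]\cup\{1\}\).  The
projection onto the invariant vectors is therefore a fixed continuous
function of this operator.  The group~\(\Gamma\) acts doubly
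transitively on the projective plane over each finite prime field.  So
it has irreducible representations of arbitrarily large finite
dimension.

\begin{definition}
  For a finite-dimensional Hilbert space~\(K\), let \(\Loc(K)\) be the
  set of finite sums
  \(\sum_\kappa a_\kappa\otimes b_\kappa\in\Bound(K\otimes K)\) such
  that
  \[
    \sum a_\kappa^*a_\kappa\le1,\quad \sum a_\kappa a_\kappa^*\le1,\quad
    \sum b_\kappa^*b_\kappa\le1,\quad \sum b_\kappa b_\kappa^*\le1.
  \]
  Let \(\Loc_0(K)\) be the convex hull of all \(a\otimes b\) with
  contractions \(a,b\in\Bound(K)\).
\end{definition}

The elements of \(\Loc(K)\) are contractions, and
\(\Loc_0(K)\subseteq\Loc(K)\).

\begin{proposition}
  \label{pro:Kazhdan}
  Let \((K_n)_{n\ge1}\) be non-zero finite-dimensional Hilbert spaces.
  There is a \(\Cst\)-subalgebra
  \[
    \mathcal E\subseteq\prod\Bound(K_n\otimes K_n)\Bigm/
    \bigoplus\Bound(K_n\otimes K_n)
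  \]
  with the following properties:
  \begin{enumerate}
  \item \label{pro:Kazhdan1}%
    \(\mathcal E\) is a quotient corner of
    \((\Bound\otimes\Bound)/J_-\);
  \item \label{pro:Kazhdan2}%
    \(\mathcal E\) is the closed linear span of the classes of some
    sequences in \(\prod\Loc(K_n)\);
  \item \label{pro:Kazhdan3}%
    \(\mathcal E\) contains the class of each sequence in
    \(\prod\Loc_0(K_n)\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  Choose irreducible representations~\(\pi_n\) of~\(\Gamma\)
  on~\(\C^{d_n}\) such that \(d_n\ge3n(\dim K_n)^4\) and
  \(d_n\ge16^n d_m\dim K_m\) for all \(m<n\).  Identify~\(\Bound\)
  with \(\Bound(\Hils)\) for
  \(\Hils\defeq\bigoplus K_n\otimes\C^{d_n}\).  Let
  \(\pi\defeq\bigoplus1\otimes\pi_n\) and
  \(\bar\pi\defeq\bigoplus1\otimes\bar\pi_n\).  The projection~\(P\)
  onto the invariant vectors of \(\pi\otimes\bar\pi\) belongs to
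  \(\Bound\otimes\Bound\).  Define isometries
  \[
    V_n\colon K_n\otimes K_n\to\Hils\otimes\Hils,\qquad
    \xi\otimes\eta\mapsto d_n^{-1/2}\sum_{l=1}^{d_n}
    (\xi\otimes e_l)\otimes(\eta\otimes e_l).
  \]
  Schur's Lemma gives \(P=\sum V_nV_n^*\).

  Let \(a,b\in\Bound\) be contractions, \(m<n\), and let \(\zeta\)
  and~\(\zeta'\) be unit vectors in \(K_n\otimes K_n\) and
  \(K_m\otimes K_m\).  View vectors in \(\Hils\otimes\Hils\) as
  Hilbert--Schmidt operators.  Then~\(V_n\zeta\) has operator norm at
  most~\(d_n^{-1/2}\).  The vector \((a\otimes b)V_m\zeta'\) has rank
  at most \(d_m\dim K_m\), and hence trace norm at most
  \((d_m\dim K_m)^{1/2}\).  So
  \(\norm{V_n^*(a\otimes b)V_m}\le4^{-n}\).  Taking adjoints gives the
  same bound for \(V_m^*(a\otimes b)V_n\).  These bounds are summable.
  So all elements of \(P(\Bound\otimes\Bound)P\) are block diagonal
  modulo compact operators, and \(x\mapsto(V_n^*xV_n)_n\) defines a
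  \Star{}homomorphism from this corner to the quotient in the
  statement.  Let~\(\mathcal E\) be its image.  If \(a\) or~\(b\) is
  compact, then \(\norm{V_n^*(a\otimes b)V_n}\to0\).  This
  proves~\ref{pro:Kazhdan1}.

  Let \(a_{ll'},b_{ll'}\in\Bound(K_n)\) be the matrix entries of the
  compressions of \(a\) and~\(b\) to \(K_n\otimes\C^{d_n}\).  Then
  \begin{equation}
    \label{eq:compress}
    V_n^*(a\otimes b)V_n=\sum_{l,l'}
    d_n^{-1/2}a_{ll'}\otimes d_n^{-1/2}b_{ll'}\in\Loc(K_n).
  \end{equation}
  This proves~\ref{pro:Kazhdan2}.  By Carath\'eodory's Theorem, an
  element of \(\Loc_0(K_n)\) is a convex combination of at most
  \(3(\dim K_n)^4\) tensor products of contractions.  Rounding the
  coefficients down to multiples of~\(1/d_n\) changes it by at
  most~\(1/n\).  The result has the form~\eqref{eq:compress} with
  diagonal matrices \((a_{ll'})\) and~\((b_{ll'})\).  Taking direct
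  sums over~\(n\) gives~\ref{pro:Kazhdan3}.
\end{proof}

\section{A rigid set of collinear pairs}
\label{sec:rigid}

We are going to encode a vector~\(y\) over~\(\F_2\) as the direction
of the line through two points \(i\) and~\(j\).  Later, each tensor
factor will act on one of the two points.  The first part of the
following proposition limits the functions of~\(y\) that arise in this
way.  The second part says that the two points cannot be moved
separately without destroying collinearity.

Let~\(M\) be a non-empty finite set and let
\(Y\defeq\F_2^M\setminus\{0\}\).  For a finite field~\(\F\) of
characteristic~\(2\), a subset \(I\subseteq\F^M\) and \(y\in Y\), let
\[
  C_y\defeq\{(i,j)\in I^2: i-j\in\F^\times\cdot y\},\qquad
  C\defeq\bigcup_{y\in Y}C_y.
\]
Let \(\Prob_y\) and~\(\Ex_y\) refer to a uniformly distributed pair
\((i,j)\in C_y\).  For a function~\(a\) from~\(I\) to a Hilbert space,
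let \(\norm{a}_2^2\defeq\Ex_{i\in I}\norm{a(i)}^2\).

\begin{proposition}
  \label{pro:rigid}
  For any \(\varepsilon>0\), there are \(\F\) and~\(I\) such that
  all~\(C_y\) are non-empty and the following holds.
  \begin{enumerate}
  \item \label{pro:rigid1}%
    If \(a,b\) are functions from~\(I\) to a Hilbert space and
    \(c_y\in\C\) satisfy \(\sum\abs{c_y}\le1\), then
    \[
      \abs[\Big]{\sum_{y\in Y}c_y\,\Ex_y\langle a(i),b(j)\rangle}
      \le\Bigl(2\max_{z\in\F_2^M}
      \abs[\Big]{\sum_{y\in Y}c_y(-1)^{y\cdot z}}+\varepsilon\Bigr)
      \norm{a}_2\norm{b}_2.
    \]
  \item \label{pro:rigid2}%
    If~\(\nu\) is a probability measure on~\(Y\) and
    \(\theta,\theta'\) are permutations of~\(I\), then
    \[
      \sum_{y\in Y}\nu(y)\,
      \Prob_y\bigl((\theta i,\theta'j)\in C\setminus\{(i,j)\}\bigr)
      \le2\max_{y\in Y}\nu(y)+\varepsilon.
    \]
  \end{enumerate}
\end{proposition}

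\begin{proof}
  Let \(N\defeq\abs{\F}\) and \(Z\defeq\F^M\).  A \emph{line} is a
  subset \(x+\F y\) with \(x\in Z\), \(y\in Y\).  Distinct elements
  of~\(Y\) are not proportional.  So each point lies on
  \(\abs Y\)~lines, and there are \(\ell\defeq\abs Y\abs Z/N\) lines.
  Two distinct lines meet at most once.  Choose \(\eta\in(0,1)\) with
  \((4\abs Y+8)\eta<\varepsilon\) and let
  \[
    c\defeq\lceil2\abs Y/\eta\rceil,\qquad c'\defeq(c\abs Y)^2,\qquad
    \delta\defeq\eta/(2\mathrm ec').
  \]
  We keep these numbers fixed and let \(N\to\infty\).  All
  terms~\(o(1)\) below are uniform in the remaining data.

  A \emph{list assignment}~\(\Theta\) assigns to each line~\(L\) a
  set~\(\Theta(L)\) of at most~\(c\) lines.  A
  \emph{\(\Theta\)-arrow} is a pair \(x\to x'\) of distinct points
  in~\(Z\) such that~\(x'\) lies on two distinct lines from
  \(\bigcup_{L\ni x}\Theta(L)\).  At most~\(c'\) such arrows start at
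  any point.  Let~\(\Pi\) be the projection in~\(\ell^2(Z)\) onto the
  span of the characteristic functions of lines.  Put each point
  of~\(Z\) into~\(I\) independently with probability~\(\delta\).  We
  claim that, with probability \(1-o(1)\),
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item \label{ran:a}%
    \(\abs{L\cap I}=(1+o(1))\delta N\) for all lines~\(L\);
  \item \label{ran:b}%
    \(\norm{\Pi1_I\Pi}\le2\delta\), where~\(1_I\) acts by
    multiplication;
  \item \label{ran:c}%
    for no list assignment~\(\Theta\) are there
    \(m\defeq\lceil\eta\delta\abs Z\rceil\) pairwise disjoint
    \(\Theta\)-arrows with all endpoints in~\(I\).
  \end{enumerate}
  Since~\(\ell\) is polynomial in~\(N\), Hoeffding's inequality
  gives~\ref{ran:a}, with error at most~\(N^{2/3}\).
  For~\ref{ran:b}, we use the matrix Chernoff inequality
  \cite[Theorem~1.1]{Tropp}: if~\(X_x\) are independent positive
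  \(d\times d\)-matrices of norm at most~\(r\) and
  \(\norm{\sum\Ex X_x}=\delta\), then \(\norm{\sum X_x}\ge2\delta\)
  has probability at most \(d(\mathrm e/4)^{\delta/r}\).  We take
  \(X_x\defeq1_I(x)(\Pi e_x)(\Pi e_x)^*\) and \(d=N^{\abs M}\).
  Since~\(\Pi\) commutes with translations,
  \(\norm{\Pi e_x}^2=\operatorname{rank}(\Pi)/\abs Z\le\abs Y/N\).  So
  we may take \(r=\abs Y/N\), and~\ref{ran:b} follows.  For a
  fixed~\(\Theta\), the probability that~\ref{ran:c} fails is at most
  \[
    \binom{c'\abs Z}{m}\delta^{2m}
    \le\Bigl(\frac{\mathrm ec'\abs Z\delta^2}{m}\Bigr)^m\le2^{-m}.
  \]
  There are at most \((\ell+1)^{c\ell}=2^{o(\abs Z)}\) list
  assignments.  This proves the claim.

  Fix~\(I\) with these three properties.  Then
  \(\abs I=(1+o(1))\delta\abs Z\) and
  \(\abs{C_y}=(1+o(1))\delta N\abs I\).  Under~\(\Prob_y\), each value
  of~\(i\) has probability \((1+o(1))/\abs I\).

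  We prove~\ref{pro:rigid1}.  Assume \(\norm a_2=\norm b_2=1\) and
  extend \(a\) and~\(b\) by zero to vector-valued elements
  of~\(\ell^2(Z)\).  Then \(\norm{\Pi a}^2\) and \(\norm{\Pi b}^2\)
  are at most \(2\delta\abs I\) by~\ref{ran:b}.  Let \(E_y\le\Pi\) be
  the projection that averages along the lines of direction~\(y\).
  Then
  \[
    \Ex_y\langle a(i),b(j)\rangle
    =\frac{N\langle E_ya,b\rangle-\langle a,b\rangle}{\abs{C_y}}
    =\frac{\langle E_y\Pi a,\Pi b\rangle}{\delta\abs I}+o(1).
  \]
  So the left side in~\ref{pro:rigid1} is at most
  \(2\norm{\sum c_yE_y}+o(1)\).  Each character~\(\chi\) of the
  additive group~\(Z\) is an eigenvector of \(\sum c_yE_y\) with
  eigenvalue \(\Ex_{x\in\F}\sum_yc_y\chi(xy)\).  For fixed~\(x\), the
  map \(y\mapsto\chi(xy)\) is a character of~\(\F_2^M\), so it has the
  form \((-1)^{y\cdot z}\).  This proves~\ref{pro:rigid1} for
  large~\(N\).

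  We prove~\ref{pro:rigid2}.  Draw~\(y\) from~\(\nu\) and then
  \((i,j)\) from~\(\Prob_y\).  By symmetry, it suffices to show that
  the event
  \begin{equation}
    \label{eq:event}
    (\theta i,\theta'j)\in C\quad\text{and}\quad\theta i\neq i
  \end{equation}
  has probability at most \(\max\nu+(2\abs Y+4)\eta+o(1)\).  Let
  \(\Theta(L)\) consist of the lines~\(L'\) with
  \(\abs{\theta(L\cap I)\cap L'}\ge\eta\delta N\).  A line has at most
  \(2\delta N\) points in~\(I\), and each point lies on
  \(\abs Y\)~lines.  Hence \(\abs{\Theta(L)}\le c\).  For the same
  reason, each~\(L'\) belongs to~\(\Theta(L)\) for at most
  \(c\)~lines~\(L\).

  Suppose~\eqref{eq:event} holds.  Let~\(L\) be the line through
  \(i,j\) and~\(L'\) the line through \(\theta i,\theta'j\).  Given
  \(j\) and~\(L\), there are only \(\abs Y\) possibilities for~\(L'\).
  So at most \(\abs Y\eta\delta N\) values of~\(i\) lead to
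  \(L'\notin\Theta(L)\).  This case has probability at most
  \(2\abs Y\eta\).

  Call \((i,y)\) \emph{marked} if \(\theta i\neq i\) and~\(\theta i\)
  lies on a line in \(\Theta(i+\F y)\).  This holds in the remaining
  case.  The points~\(i\) that are marked for only one~\(y\)
  contribute probability at most \(\max\nu+o(1)\).  Let~\(i\) be
  marked for \(y_1\neq y_2\), and choose
  \(L_1'\in\Theta(i+\F y_1)\) and \(L_2'\in\Theta(i+\F y_2)\)
  through~\(\theta i\).  If \(L_1'=L_2'\), then~\(i\) is the
  intersection of two lines whose lists have a common member.  There
  are at most \(\ell c^2=o(\abs I)\) such points.  If
  \(L_1'\neq L_2'\), then \(i\to\theta i\) is a \(\Theta\)-arrow.
  Since~\(\theta\) is injective, these arrows form disjoint paths and
  cycles.  So we may select a third of them that are pairwise
  disjoint.  By~\ref{ran:c}, there are fewer than~\(3m\) of them.
  Thus the points that are marked more than once have probability at
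  most~\(4\eta\) for large~\(N\).
\end{proof}

\section{Hidden signs on a graph}
\label{sec:signs}

Let~\(X\) be a non-empty finite set and let~\(S\) be a non-empty
finite family of permutations of~\(X\).  Define unitaries
on~\(\ell^2(X)\) by \(u_se_v\defeq e_{sv}\).  Distances and balls
in~\(X\) refer to the graph with an edge between \(v\) and~\(sv\) for
each \((s,v)\in S\times X\).  For a matrix \(T=(T_{v'v})\)
on~\(\ell^2(X)\) and an integer \(\rho\ge1\), let~\(T^{(\rho)}\) be
the matrix that keeps only the entries where \(v\) and~\(v'\) have
distance greater than~\(2\rho\).

\begin{proposition}
  \label{pro:signs}
  Let \(0<\varepsilon<1\).  There are a finite-dimensional Hilbert
  space~\(K\), operators \(h\) and~\(t_s\), \(s\in S\), in
  \(\Loc_0(K)\), and a random isometry
  \(U\colon\ell^2(X)\to K\otimes K\), defined on a finite probability
  space, such that:
  \begin{enumerate}
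  \item \label{pro:signs1}%
    \(h\) is positive with spectrum in \([0,1/4]\cup\{1/2,1\}\), and
    its spectral projection~\(R\) at~\(1/2\) satisfies \(RU=U\);
  \item \label{pro:signs2}%
    \(\max_s\norm{6U^*t_sU-u_s}\le\varepsilon\) with probability at
    least \(1-\varepsilon\).
  \end{enumerate}
  In addition, any \(t\in\Loc(K)\) and the random matrix
  \(T\defeq U^*tU\) satisfy:
  \begin{enumerate}[resume]
  \item \label{pro:signs3}%
    \(\Ex\norm{(R-UU^*)tU}^2\le\varepsilon\);
  \item \label{pro:signs4}%
    \(\sum_{v'}\abs{T_{v'v}}\le1\) for all \(v\in X\);
  \item \label{pro:signs5}%
    if \(p,\rho\ge1\) are integers, all balls of radius~\(2\rho\) have
    at most~\(b\) elements, and \(\varphi,\psi\in\ell^2(X)\) are unit
    vectors with \(\norm\varphi_\infty^2,\norm\psi_\infty^2\le\lambda\),
    then
    \[
      \Ex\abs{\langle T^{(\rho)}\varphi,\psi\rangle}^{2p}
      \le2\cdot4^{-2p\rho}+\varepsilon+24p^2b\lambda.
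    \]
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let~\(k\) be a large integer and
  \(M\defeq(S\times X\times\{1,\dotsc,k\})\sqcup\{*\}\).  Take
  independent random bits \(r_v\) and~\(\zeta_{s,v,l}\) in~\(\F_2\),
  where~\(r_v\) is uniform and \(\zeta_{s,v,l}=1\) with
  probability~\(1/4\).  Define a random element \(y\in Y\) by
  \[
    y_{s,v,l}\defeq r_v+r_{sv}+\zeta_{s,v,l},\qquad y_*\defeq1.
  \]
  Its distribution~\(\nu\) satisfies \(\max\nu\le(3/4)^k\).  Let
  \(\varepsilon'\defeq\varepsilon/(2\abs X^2)\).  By the law of large
  numbers, we may fix~\(k\) such that \(2\max\nu\le\varepsilon'\) and,
  with probability at least \(1-\varepsilon\),
  \begin{equation}
    \label{eq:LLN}
    \abs[\Big]{\frac2k\sum_{l=1}^k(-1)^{\zeta_{s,v,l}}-1}
    \le\varepsilon\qquad\text{for all }(s,v)\in S\times X.
  \end{equation}
  Take \(\F\) and~\(I\) from Proposition~\ref{pro:rigid} for \(M\)
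  and~\(\varepsilon'\).  Given \(r\) and~\(\zeta\), draw \((i,j)\)
  uniformly from~\(C_y\).  Let
  \[
    K\defeq\ell^2(I\times X),\qquad
    Ue_v\defeq(-1)^{r_v}e_{i,v}\otimes e_{j,v}.
  \]

  \ref{pro:signs1}.  For \(z\in\F_2^M\) and a function
  \(f\colon\F\times X\to\{\pm1\}\), let~\(a_{z,f}\) be the diagonal
  operator on~\(K\) with entries \(f(z\cdot i',v)\) for
  \((i',v)\in I\times X\).  Let~\(h\) be the average of
  \(a_{z,f}\otimes a_{z,f}\) over all \(z\) and~\(f\).  Its eigenvalue
  on \(e_{i',v}\otimes e_{j',v'}\) is zero if \(v\neq v'\).  Otherwise
  it is the proportion of~\(z\) with \(z\cdot(i'-j')=0\).  This
  is~\(2^{-d}\), where~\(d\) is the dimension of the \(\F_2\)-span of
  the coordinates of \(i'-j'\).  Now \(d=1\) if and only if
  \((i',j')\in C\).  So~\(R\) projects onto the span of the vectors
  \(e_{i',v}\otimes e_{j',v}\) with \((i',j')\in C\) and \(v\in X\).

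  \ref{pro:signs2}.  For \(1\le l\le k\) and an additive
  character~\(\chi\) of~\(\F\), define a unitary on~\(K\) by
  \(a_{s,l,\chi}e_{i',v}\defeq\chi(i'_{s,v,l})e_{i',sv}\).  Let
  \[
    t_s\defeq\tfrac23\,\Ex_{l,\chi}\,a_{s,l,\chi}\otimes a_{s,l,\chi}
    -\tfrac13(1\otimes u_s)\otimes(1\otimes u_s)\in\Loc_0(K).
  \]
  The average of \(\chi(i_{s,v,l})\chi(j_{s,v,l})\) over~\(\chi\)
  is~\(1\) if \(y_{s,v,l}=0\) and~\(0\) otherwise.  Hence
  \[
    U^*t_sUe_v
    =\tfrac13(-1)^{r_v+r_{sv}}\,\Ex_l(-1)^{y_{s,v,l}}e_{sv}
    =\tfrac13\,\Ex_l(-1)^{\zeta_{s,v,l}}e_{sv}.
  \]
  So~\eqref{eq:LLN} implies~\ref{pro:signs2}.

  Now let \(t=\sum a_\kappa\otimes b_\kappa\in\Loc(K)\).  For
  \(x,x'\in I\times X\), let
  \[
    \alpha(x',x)\defeq\sum_\kappa\abs{\langle a_\kappa e_x,e_{x'}\rangle}^2,
    \qquad
    \beta(x',x)\defeq\sum_\kappa\abs{\langle b_\kappa e_x,e_{x'}\rangle}^2.
  \]
  These matrices are doubly substochastic, that is, their row and
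  column sums are at most~\(1\).  The matrix entry of~\(t\) from
  \(e_{x_1}\otimes e_{x_2}\) to \(e_{x_1'}\otimes e_{x_2'}\) is an
  inner product of two vectors indexed by~\(\kappa\).  The first
  depends only on \((x_1',x_1)\) and has squared norm
  \(\alpha(x_1',x_1)\).  The second depends only on \((x_2',x_2)\) and
  has squared norm \(\beta(x_2',x_2)\).

  \ref{pro:signs3}.  The description of~\(R\) gives
  \[
    \norm{(R-UU^*)tU}_\HS^2\le\sum_{v,v'\in X}\
    \sum_{(i',j')\in C\setminus\{(i,j)\}}
    \alpha\bigl((i',v'),(i,v)\bigr)\,\beta\bigl((j',v'),(j,v)\bigr).
  \]
  For fixed \(v,v'\), the two factors are doubly substochastic
  matrices on~\(I\).  By Birkhoff's Theorem, they are bounded
  entrywise by convex combinations of permutation matrices.  So the
  inner sum has expectation at most~\(2\varepsilon'\) by
  Proposition~\ref{pro:rigid}.\ref{pro:rigid2}.  This
  proves~\ref{pro:signs3}.

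  \ref{pro:signs4}.  Let
  \(\alpha_i(v',v)\defeq\alpha((i,v'),(i,v))\) and define~\(\beta_j\)
  similarly.  These are doubly substochastic matrices on~\(X\), and
  \(\abs{T_{v'v}}\le(\alpha_i(v',v)+\beta_j(v',v))/2\).

  \ref{pro:signs5}.  Expand
  \(\abs{\langle T^{(\rho)}\varphi,\psi\rangle}^{2p}\) as a sum over
  tuples \((v_q,v_q')_{q=1}^{2p}\), where \(v_q\) and~\(v_q'\) have
  distance greater than~\(2\rho\).  Fix such a tuple.  Let~\(\Xi\) be
  the product of the entries~\(T_{v_q'v_q}\), with the last~\(p\) of
  them conjugated.  Taking tensor products of the vectors above, we
  write
  \[
    \Xi=\epsilon\cdot\langle A(i),B(j)\rangle,\qquad
    \epsilon\defeq\prod_q(-1)^{r_{v_q}+r_{v_q'}},
  \]
  where \(\norm{A(i)}^2=\prod_q\alpha_i(v_q',v_q)\) and
  \(\norm{B(j)}^2=\prod_q\beta_j(v_q',v_q)\).  Apply
  Proposition~\ref{pro:rigid}.\ref{pro:rigid1} with
  \(c_{y_0}\defeq\Ex(\epsilon\cdot1_{y=y_0})\).  This gives
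  \begin{equation}
    \label{eq:moment}
    \abs{\Ex\,\Xi}\le\frac{2\phi+\varepsilon}{2}
    \Bigl(\Ex_{i\in I}\prod_q\alpha_i(v_q',v_q)
    +\Ex_{j\in I}\prod_q\beta_j(v_q',v_q)\Bigr),
  \end{equation}
  where \(\phi\defeq\max_z\abs{\Ex(\epsilon\cdot(-1)^{y\cdot z})}\le1\).

  Call the tuple \emph{separated} if any two of its \(4p\)~endpoints
  have distance greater than~\(2\rho\).  We claim that then
  \(\phi\le2^{-4p\rho}\).  The coordinate~\(z_*\) only contributes a
  sign.  View the rest of~\(z\) as a set of edges in the graph
  on~\(X\) with \(k\)~copies of each edge.  The expectation over~\(r\)
  vanishes unless the vertices of odd degree in~\(z\) are exactly the
  \(4p\)~endpoints.  In that case, \(z\) contains a simple path from
  each endpoint to another one.  The first \(\rho\)~edges of these
  paths lie in disjoint balls.  So~\(z\) has at least \(4p\rho\)
  edges.  Each of them contributes a factor~\(1/2\) to the expectation
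  over~\(\zeta\).  This proves the claim.

  It remains to multiply~\eqref{eq:moment} by
  \(\prod_q\abs{\varphi(v_q)\psi(v_q')}\) and sum over all tuples.
  Fix~\(i\) and give the pair \((v,v')\) the weight
  \(\alpha_i(v',v)\abs{\varphi(v)\psi(v')}\).  The total weight is at
  most~\(1\) by the Cauchy--Schwarz inequality.  The pairs with an
  endpoint in a set \(X'\subseteq X\) have weight at most
  \(2\abs{X'}\lambda\).  If a tuple is not separated, then one of its
  pairs meets the two balls of radius~\(2\rho\) around the endpoints
  of an earlier pair.  So these tuples have product weight at most
  \(\binom{2p}{2}\cdot4b\lambda\le8p^2b\lambda\).  The same holds
  for~\(\beta_j\).  For these tuples we use
  \(2\phi+\varepsilon\le3\), and~\ref{pro:signs5} follows.
\end{proof}

\section{Symmetric groups and free groups}
\label{sec:symmetric}

Proposition~\ref{pro:signs} lets us ignore matrix entries between
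distant vertices.  What remains are words in the unitaries~\(u_s\),
multiplied by arbitrary functions on~\(X\).  We now choose a graph and
a subspace of~\(\ell^2(X)\) on which these functions act as scalars,
up to a negligible error.

\subsection{Matrix coefficients of the standard representation}

Let \(k\ge4\) be even and let~\(G\) be the symmetric group on
\(k\)~letters.  It acts irreducibly on the space~\(V\) of vectors
in~\(\C^k\) with sum zero.  Let
\(x_0\defeq(1,\dotsc,1,-1,\dotsc,-1)\in V\).

\begin{lemma}
  \label{lem:symmetric}
  \begin{enumerate}
  \item \label{lem:symmetric1}%
    There is a probability measure~\(\mu\) on~\(G\) such that left
    convolution by~\(\mu\) on~\(\ell^2(G)\) is self-adjoint, has
    spectrum in \([0,\mathrm e^{-3/2}]\cup\{\mathrm e^{-1},1\}\), and
    has the functions \(g\mapsto\langle g\xi,x_0\rangle\),
    \(\xi\in V\), as its eigenspace for~\(\mathrm e^{-1}\).
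  \item \label{lem:symmetric2}%
    If \(x_1\in Gx_0\) and \(f\colon G\to\C\) satisfies
    \(\abs f\le1\), then, as operators on~\(V\),
    \[
      \norm[\Big]{\Ex_{g}\,f(g)\,(g^{-1}x_1)(g^{-1}x_0)^*
        -\frac{\langle x_1,x_0\rangle}{k-1}(\Ex f)\cdot1}_\HS\le4.
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let \(\Delta\defeq\sum_\tau(1-\tau)\), summed over all
  transpositions.  This central element of~\(\C[G]\) acts by~\(0\) in
  the trivial representation, by~\(k\) in~\(V\), and by scalars that
  are at least \(2k-2\) in the other irreducible representations.
  This follows from the Frobenius formula for the character of a
  transposition and its monotonicity in the dominance order
  (see~\cite{DS}).  Let~\(\mu\) be the convolution of the probability
  measure \(\exp(-\Delta/k)\) with the uniform measure on the
  stabiliser of~\(x_0\).  The fixed vectors of this stabiliser
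  in~\(V\) are the multiples of~\(x_0\).  So the Peter--Weyl
  decomposition gives~\ref{lem:symmetric1}.

  Let \(x\defeq g^{-1}x_0\) and \(x'\defeq g^{-1}x_1\) for uniformly
  distributed \(g\in G\).  Schur's Lemma gives
  \(\Ex\,x'x^*=\langle x_1,x_0\rangle/(k-1)\) and
  \(\Ex\,xx^*=\Ex\,x'(x')^*=k/(k-1)\le2\).  By duality and the
  Cauchy--Schwarz inequality, \ref{lem:symmetric2} follows if
  \(\langle Ax,x'\rangle\) has variance at most \(16\norm A_\HS^2\)
  for all \(A\in\Bound(V)\).  Since \(\Delta\ge k\) on functions with
  mean zero, this variance is at most
  \begin{equation}
    \label{eq:Poincare}
    \frac1{2k}\sum_\tau
    \Ex\abs{\langle A\tau x,\tau x'\rangle-\langle Ax,x'\rangle}^2.
  \end{equation}
  The difference here is
  \(\langle A(\tau x-x),\tau x'\rangle+\langle Ax,\tau x'-x'\rangle\).
  If~\(\tau\) exchanges \(l\) and~\(l'\), let
  \(e_\tau\defeq e_l-e_{l'}\).  Both \(\tau x-x\) and \(\tau x'-x'\)
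  belong to \(\{0,\pm2e_\tau\}\), and~\(\tau x'\) has the same
  distribution as~\(x'\).  So the two terms have second moments at
  most \(8\norm{Ae_\tau}^2\) and \(8\norm{A^*e_\tau}^2\).  Since
  \(\sum_\tau e_\tau e_\tau^*=k\) on~\(V\), the
  expression~\eqref{eq:Poincare} is at most \(16\norm A_\HS^2\).
\end{proof}

\subsection{The graphs}

Fix \(n\ge1\).  We make five choices, in the order given.

First, the representations with finite image are dense in the unitary
dual of~\(F(n)\) by \cite[Theorem~2.2]{LS}.  So the norm in
\(\Cst(F(n))\) is the supremum of the norms in the regular
representations~\(\lambda_Q\) of the finite quotients~\(Q\).  By
compactness, there is one finite quotient~\(Q\) with
\begin{equation}
  \label{eq:FD}
  \norm{\lambda_Q(f)}\ge\norm f_{\Cst(F(n))}-1/n
\end{equation}
for all~\(f\) with \(\norm f_1\le n\) that are supported on words of
length at most~\(n\).  Let \(q_1,\dotsc,q_n\in Q\) be the images of
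the free generators.

Secondly, let \(b_n\defeq(2n+2\abs{S_0}+3)^{2n}\), choose an odd
number \(m_n\ge nb_n^2\), and let \(k\defeq(m_n+1)\abs Q\).  Define
\(G\), \(V_n\defeq V\), \(x_0\) and~\(\mu\) as above.  A free action
on \(k\)~letters embeds~\(Q\) into~\(G\).  Let~\(\sigma_n\) be the
resulting representation of~\(F(n)\) on~\(V_n\).  It contains
\(m_n\)~orthogonal copies of~\(\lambda_Q\).

Thirdly, choose a finite \(1/4\)-net~\(\mathcal N\) in the unit sphere
of~\(V_n\).  Let \(\eta\defeq1/(3n^2\abs{\mathcal N}^2)\) and choose
an integer \(p\ge1\) with \(2\cdot4^{-p}\le\eta\).

Fourthly, choose a finite quotient~\(\Lambda\) of~\(\Gamma\) and a map
\(\gamma\colon\Lambda\to G\) such that the image of the uniform
measure is within~\(1/n\) of~\(\mu\) in~\(\ell^1(G)\) and
\(4^{2pn}\cdot24p^2b_nk/\abs\Lambda\le\eta\).  Any sufficiently
large~\(\Lambda\) allows this.  Let \(X_n\defeq G\times\Lambda\).
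Let~\(S_n\) consist of the following permutations of~\(X_n\):
\begin{alignat}{2}
  \label{eq:gen1}
  (g,w)&\mapsto(gq_l^{-1},w),&\qquad&l=1,\dotsc,n,\\
  \label{eq:gen2}
  (g,w)&\mapsto(g,sw),&&s\in S_0,\\
  \label{eq:gen3}
  (g,w)&\mapsto(\gamma(w)g,w).
\end{alignat}
There are at most~\(b_n\) words of length at most~\(2n\) in these
permutations and their inverses.  Define
\[
  W_n\colon V_n\to\ell^2(X_n),\qquad
  (W_n\xi)(g,w)\defeq
  \Bigl(\frac{k-1}{k\abs{X_n}}\Bigr)^{1/2}\langle g\xi,x_0\rangle.
\]
This is an isometry by Schur's Lemma, and
\(\norm{W_n\xi}_\infty^2\le k/\abs\Lambda\) for unit vectors~\(\xi\).
If~\(s\) is the permutation in~\eqref{eq:gen1}, then
\(u_sW_n=W_nq_l\).

Finally, apply Proposition~\ref{pro:signs} to \(X_n\), \(S_n\) and
\(\varepsilon\defeq4^{-2pn}\eta\le1/n\).  Denote the resulting objects
by \(K_n\), \(h_n\), \(R_n\) and~\(U\), and the probability space
by~\(\Omega_n\).

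\begin{lemma}
  \label{lem:compression}
  Let \(t\in\Loc(K_n)\).  With probability at least \(1-1/n\), the
  following holds for all \(\rho\in\{1,\dotsc,n\}\).  There are
  \(f\in\C[F(n)]\), supported on words of length at most~\(2\rho\),
  and \(z\in\Bound(V_n)\) such that
  \[
    \norm f_1\le1,\qquad\norm z_\HS\le4b_n,\qquad
    \norm{W_n^*U^*tUW_n-\sigma_n(f)-z}\le4^{1-\rho}.
  \]
\end{lemma}

\begin{proof}
  Let \(T\defeq U^*tU\), \(\rho\le n\) and \(\xi,\xi'\in\mathcal N\).
  By Markov's inequality and
  Proposition~\ref{pro:signs}.\ref{pro:signs5}, the event
  \(\abs{\langle T^{(\rho)}W_n\xi,W_n\xi'\rangle}>2\cdot4^{-\rho}\)
  has probability at most
  \[
    2\cdot4^{-p}+4^{2pn}\bigl(\varepsilon+24p^2b_nk/\abs\Lambda\bigr)
    \le3\eta.
  \]
  There are \(n\abs{\mathcal N}^2\) such events.  So none of them
  occurs with probability at least \(1-1/n\).  Then
  \(\norm{W_n^*T^{(\rho)}W_n}\le4^{1-\rho}\) for all \(\rho\le n\)
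  because~\(\mathcal N\) is a \(1/4\)-net.

  It remains to write \(W_n^*(T-T^{(\rho)})W_n\) as
  \(\sigma_n(f)+z\).  A word~\(u\) of length at most~\(2\rho\) in the
  permutations \eqref{eq:gen1}--\eqref{eq:gen3} and their inverses
  acts by
  \[
    u(g,w)=\bigl(\gamma_u(w)gq_u^{-1},s_uw\bigr).
  \]
  Here \(\gamma_u(w)\in G\), \(s_u\in\Gamma\), and \(q_u\in Q\) is the
  image of an element \(\tilde q_u\in F(n)\) of length at
  most~\(2\rho\).  For each pair \((v,v')\) of distance at
  most~\(2\rho\), select one such word with \(uv=v'\).  Let
  \(f_u(v)\defeq T_{uv,v}\) if~\(u\) is selected for \((v,uv)\), and
  \(f_u(v)\defeq0\) otherwise.  Then \(\sum_u\abs{f_u(v)}\le1\) by
  Proposition~\ref{pro:signs}.\ref{pro:signs4}.  The definition
  of~\(W_n\) gives
  \[
    W_n^*(T-T^{(\rho)})W_n=\frac{k-1}{k}\sum_uq_u\,
    \Ex_{w}\Ex_{g}\,f_u(g,w)\,
    \bigl(g^{-1}\gamma_u(w)^{-1}x_0\bigr)(g^{-1}x_0)^*.
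  \]
  Apply Lemma~\ref{lem:symmetric}.\ref{lem:symmetric2} for each \(u\)
  and~\(w\).  The right side becomes \(\sigma_n(f)+z\) with
  \(\norm z_\HS\le4b_n\) and
  \[
    f\defeq\sum_u\Bigl(\Ex_w\Ex_g\,f_u(g,w)
    \frac{\langle\gamma_u(w)^{-1}x_0,x_0\rangle}{k}\Bigr)\tilde q_u.
  \]
  Since \(\norm{x_0}^2=k\), we have \(\norm f_1\le1\).
\end{proof}

\subsection{Passing to the limit}

Let \(\Omega\defeq\bigsqcup_n\Omega_n\).  In formulas that involve
\(\omega\in\Omega\), the letter~\(n\) is the index with
\(\omega\in\Omega_n\).  The subsets of~\(\Omega\) whose probability
in~\(\Omega_n\) tends to~\(1\) form a proper filter.  Let~\(\U\) be an
ultrafilter that contains it.  Then \(n\to\infty\) along~\(\U\).

Let~\(\mathcal J\) be the ideal in the ultraproduct
\(\prod_\U\Bound(V_n)\) that is the closure of the set of bounded
families~\((z_\omega)\) with
\(\lim_\U\norm{z_\omega}_\HS^2/m_n=0\).  Let~\(\mathcal D_0\) be the
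\Star{}algebra of families \(f=(f_\omega)\) with
\(f_\omega\in\C[F(n)]\) for which \(\norm{f_\omega}_1\) and the word
lengths in the support of~\(f_\omega\) are uniformly bounded.  The
representations~\(\sigma_n\) define a \Star{}homomorphism
\[
  \sigma\colon\mathcal D_0\to
  \Bigl(\prod\nolimits_\U\Bound(V_n)\Bigr)\Bigm/\mathcal J.
\]
Let~\(\mathcal D\) be the closure of its image.  Let~\(\mathcal Y\) be
the ultraproduct of the sets \(\{1,\dotsc,n\}\) along~\(\U\).  Then
\(F(\mathcal Y)\) is the group of families \(g_\omega\in F(n)\) of
bounded length, modulo equality on a set in~\(\U\).  For
\(f\in\mathcal D_0\), define \(\hat f\in\ell^1(F(\mathcal Y))\) by
\(\hat f(g)\defeq\lim_\U f_\omega(g_\omega)\).

\begin{lemma}
  \label{lem:atomic}
  There is a \Star{}homomorphism
  \(\mathcal D\to\Cst(F(\mathcal Y))\) with
  \(\sigma(f)\mapsto\hat f\) for all \(f\in\mathcal D_0\).
\end{lemma}

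\begin{proof}
  The map \(f\mapsto\hat f\) is linear and preserves adjoints.  Let
  \(f,f'\in\mathcal D_0\), \(g\in F(\mathcal Y)\) and \(\delta>0\).
  The set~\(H\) of all~\(x\) with \(\abs{\hat f(x)}\ge\delta\) is
  finite.  For \(\U\)-almost all~\(\omega\), we have
  \(\abs{f_\omega}\le\delta\) outside \(\{x_\omega:x\in H\}\), because
  a family of exceptions would define another element of~\(H\).  So
  both \(\widehat{f*f'}(g)\) and \((\hat f*\hat f')(g)\) are within
  \(\delta\sup\norm{f'_\omega}_1\) of
  \(\sum_{x\in H}\hat f(x)\hat f'(x^{-1}g)\).  Thus
  \(f\mapsto\hat f\) is multiplicative.  It remains to prove
  \begin{equation}
    \label{eq:norms}
    \norm{\hat f}_{\Cst(F(\mathcal Y))}
    \le\lim_\U{}\norm{f_\omega}_{\Cst(F(n))}\le\norm{\sigma(f)}.
  \end{equation}

  For a subgroup of a discrete group, the full \(\Cst\)-algebra embeds
  into that of the group, and restriction of functions is a
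  conditional expectation onto it.  Let
  \(\mathcal Y_0\subseteq\mathcal Y\) be finite.  For \(\U\)-almost
  all~\(\omega\), it is represented by distinct generators
  of~\(F(n)\), which generate a copy of \(F(\mathcal Y_0)\).  The
  restrictions of~\(f_\omega\) to these copies are supported in a
  fixed finite set and converge to the restriction of~\(\hat f\).  So
  the latter has norm at most \(\lim_\U\norm{f_\omega}\).
  As~\(\mathcal Y_0\) grows, these restrictions of~\(\hat f\) converge
  to~\(\hat f\) in~\(\ell^1\).  This proves the first inequality
  in~\eqref{eq:norms}.

  Let \(\lim_\U\norm{z_\omega}_\HS^2/m_n=0\).  On one of the
  \(m_n\)~orthogonal copies of~\(\lambda_Q\) in~\(V_n\), the
  operator~\(z_\omega\) has norm at most
  \(\norm{z_\omega}_\HS/\sqrt{m_n}\).  So
  \(\lim_\U\norm{\sigma_n(f_\omega)+z_\omega}
  \ge\lim_\U\norm{\lambda_Q(f_\omega)}\).  Now~\eqref{eq:FD} gives the
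  second inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{pro:free}}]
  Let~\(\mathcal E\) be the quotient corner of
  \((\Bound\otimes\Bound)/J_-\) that Proposition~\ref{pro:Kazhdan}
  associates to~\((K_n)\).  It contains~\((h_n)\), and hence the
  projection \(R\defeq(R_n)\).  Consider the completely positive
  contraction
  \[
    \Psi\colon\mathcal E\to\prod\nolimits_\U\Bound(\ell^2(X_n)),\qquad
    (x_n)\mapsto(U_\omega^*x_nU_\omega).
  \]
  It satisfies \(\Psi(x)=\Psi(RxR)\).  If \(x_n\in\Loc(K_n)\) for
  all~\(n\), then Proposition~\ref{pro:signs}.\ref{pro:signs3} and
  Markov's inequality imply
  \[
    \lim_\U{}\norm{(R_n-U_\omega U_\omega^*)x_nU_\omega}=0.
  \]
  This extends to all \(x\in\mathcal E\) by
  Proposition~\ref{pro:Kazhdan}.\ref{pro:Kazhdan2}.  Hence~\(\Psi\) is
  multiplicative on \(R\mathcal ER\).  So
  \(\mathcal A\defeq\Psi(\mathcal E)\) is a \(\Cst\)-algebra and a
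  quotient corner of~\(\mathcal E\).  By Propositions
  \ref{pro:Kazhdan}.\ref{pro:Kazhdan3}
  and~\ref{pro:signs}.\ref{pro:signs2}, it contains~\((u_{s_n})\) for
  every choice of \(s_n\in S_n\).

  We claim that the projection \(e\defeq(W_nW_n^*)\) belongs
  to~\(\mathcal A\).  Let~\(P_n\) be the projection onto the functions
  on \(G\times\Lambda\) that do not depend on the second variable.
  Property~(T) and the permutations~\eqref{eq:gen2} show that
  \((P_n)\in\mathcal A\).  Let~\(s_n\) be the
  permutation~\eqref{eq:gen3}.  On the range of~\(P_n\), the operator
  \(P_nu_{s_n}P_n\) is within~\(1/n\) of left convolution by~\(\mu\).
  So Lemma~\ref{lem:symmetric}.\ref{lem:symmetric1} and functional
  calculus give \(e\in\mathcal A\).

  Conjugation by the isometries~\(W_n\) now defines a
  \Star{}homomorphism
  \[
    \Phi\colon e\mathcal Ae\to
    \Bigl(\prod\nolimits_\U\Bound(V_n)\Bigr)\Bigm/\mathcal J.
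  \]
  Let \(x\in\mathcal E\) be represented by a sequence in
  \(\prod\Loc(K_n)\) and fix \(\rho\ge1\).  The conclusion of
  Lemma~\ref{lem:compression} holds for \(\U\)-almost all~\(\omega\).
  It gives \(f\in\mathcal D_0\) and operators~\(z_\omega\) with
  \(\norm{z_\omega}\le3\) and \(\norm{z_\omega}_\HS^2/m_n\le16/n\).
  So \((z_\omega)\in\mathcal J\) and
  \(\norm{\Phi(e\Psi(x)e)-\sigma(f)}\le4^{1-\rho}\).  Since~\(\rho\)
  is arbitrary and these~\(x\) span a dense subspace
  of~\(\mathcal E\), the image of~\(\Phi\) lies in~\(\mathcal D\).

  Composing with Lemma~\ref{lem:atomic}, we get a \Star{}homomorphism
  \(e\mathcal Ae\to\Cst(F(\mathcal Y))\).  For \(a\in(0,1]\), the
  function \(\omega\mapsto\lceil an\rceil\) defines
  \(y_a\in\mathcal Y\).  These elements are distinct.  The
  permutations~\eqref{eq:gen1} with \(l=\lceil an\rceil\) give an
  element of \(e\mathcal Ae\) that is mapped to the generator~\(y_a\).
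  Send all other generators of \(F(\mathcal Y)\) to~\(1\).  This gives
  a surjection from \(e\mathcal Ae\) onto \(\Cst(F((0,1]))\).  So the
  latter is a quotient corner of~\(\mathcal A\), and hence of
  \((\Bound\otimes\Bound)/J_-\).
\end{proof}

This finishes the proof of Theorem~\ref{the:main}.

\section{Applications and examples}
\label{sec:applications}

\subsection{Ideals and prime ideals}

\begin{corollary}
  The \(\Cst\)-algebra \(\Bound\otimes\Bound\) has exactly \(2^\cont\)
  ideals and exactly \(2^\cont\) primitive ideals.
\end{corollary}

\begin{proof}
  It has only \(2^\cont\) subsets.  The free group on~\(\cont\)
  generators has \(2^\cont\) characters.  Now use
  Corollary~\ref{cor:spaces}.
\end{proof}

Dixmier asked whether prime \(\Cst\)-algebras are primitive.  The
first counterexample is due to Weaver~\cite{Weaver}, and it was
designed for this purpose.  Our theorem shows that the phenomenon
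already occurs in a quotient of \(\Bound\otimes\Bound\).

\begin{corollary}
  There is a prime ideal in \(\Bound\otimes\Bound\) that is not
  primitive.
\end{corollary}

\begin{proof}
  Katsura~\cite{Katsura} builds a prime, non-primitive AF-algebra~\(D\)
  from any uncountable set.  For a set of size~\(\aleph_1\), it has
  density~\(\aleph_1\) and hence cardinality~\(\cont\).  Take
  \(J\subseteq J'\) as in Theorem~\ref{the:main}.\ref{the:main3}.
  Then \(J'/J\) is prime and not primitive.  Let~\(\mathfrak p\) be
  the largest ideal in \(\Bound\otimes\Bound\) with
  \(\mathfrak p\cap J'=J\).  It is prime because \(J'/J\) is.  An
  irreducible representation with kernel~\(\mathfrak p\) would
  restrict to a faithful irreducible representation of~\(J'/J\).
\end{proof}

\begin{remark}
  Every \(\Cst\)-completion of \(\Bound\odot\Bound\) has
  \((\Bound\otimes\Bound)/J_-\) as a quotient, and so has
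  \(\Calk\otimes_{\max}\Calk\).  Hence the equivalence between
  \ref{the:main1} and~\ref{the:main2} in Theorem~\ref{the:main} holds
  for all these algebras.  The passage to hereditary subalgebras
  cannot be avoided, as any non-zero quotient of them contains a
  proper isometry.
\end{remark}

\subsection{Fibres of quasi-orbit maps}

\begin{example}
  Embed \(A=\Bound\) into \(B=\Bound\otimes\Bound\) as the first
  factor.  By \cite[Section~7.1]{KM}, the quasi-orbit space is
  \(\check A=\{0,\Comp\}\), and the quasi-orbit map is
  \(\varrho(\mathfrak p)=\mathfrak p\cap A\).  A primitive ideal that
  contains~\(J_-\) is mapped to~\(\Comp\).  So
  Theorem~\ref{the:main}.\ref{the:main3} shows that the fibre
  \(\varrho^{-1}(\Comp)\) contains~\(\check D\) as a locally closed
  subspace for every \(\Cst\)-algebra~\(D\) of cardinality at
  most~\(\cont\).  The quasi-orbit map for the second factor is
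  constant on these subspaces as well.
\end{example}

A separable part of this example has the analogous property.

\begin{corollary}
  There is a separable unital \(\Cst\)-algebra~\(A\) with exactly one
  non-trivial ideal such that every separable \(\Cst\)-algebra is
  isomorphic to a hereditary subalgebra in a quotient of
  \(A\otimes A\).
\end{corollary}

\begin{proof}
  By Proposition~\ref{pro:free}, there are a quotient map~\(\pi\) on
  \(\Bound\otimes\Bound\) and a projection~\(p\) in its image with
  \(p\pi(\Bound\otimes\Bound)p\cong\Cst(F(\N))\).  This corner is
  separable.  So it lies in \(\pi(A\otimes A)\) for some separable
  unital \(\Cst\)-algebra~\(A\) with
  \(\Comp\subseteq A\subseteq\Bound\).  For \(x\in\Calk\) of
  norm~\(1\), there are \(a,b\in\Calk\) of norm at most~\(2\) with
  \(axb=1\).  Adjoin lifts of such elements for a countable dense set
  of~\(x\) in the unit sphere of \(A/\Comp\), and repeat this
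  countably often.  This enlarges~\(A\) so that \(A/\Comp\) becomes
  simple.  Then~\(\Comp\) is the only non-trivial ideal in~\(A\), and
  \(\Cst(F(\N))\) is a quotient corner of \(A\otimes A\).  Every
  separable \(\Cst\)-algebra is an ideal in a quotient of
  \(\Cst(F(\N))\).
\end{proof}

\end{document}
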